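# Poincaré inequalities on $\mathbb R^d$ with prescribed Hausdorff and analytic dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all integers $d\ge3$, $k\ge1$ and every real $Q>\max\{d,k+1\}$, we construct an Ahlfors $Q$-regular, linearly locally contractible metric on $\mathbb R^d$ that supports a $1$-Poincaré inequality and has analytic dimension $k$. All its weak tangents have the same properties. Apart from the Euclidean case $Q=k=d$ and the endpoint $Q=k+1>d$, this range of parameters is also necessary.

## 1. Introduction

A metric measure space $(X,\mathsf d,\mu)$ is *Ahlfors $Q$-regular* if $\mu(B(p,r))\asymp r^Q$. It is *linearly locally contractible* (LLC) if every ball $B(p,r)$ contracts inside $B(p,Kr)$. It satisfies the *Poincaré inequality* if, for all Lipschitz $f$ and all balls $B=B(p,r)$,
$$\int_B|f-f_B|\,d\mu\le Kr\int_{B(p,Kr)}\operatorname{Lip}f\,d\mu .\tag{PI}$$
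By Cheeger [Ch], a complete doubling space with (PI) has charts in which Lipschitz functions are differentiable almost everywhere. The largest dimension of a chart is the *analytic dimension*.

Kleiner and Schioppa [KS, Question 1.3] asked which analytic and Hausdorff dimensions occur when such a space and all its weak tangents are homeomorphic to $\mathbb R^d$. In particular, they asked for an example homeomorphic to $\mathbb R^3$ of analytic dimension $1$, and for one that is $Q$-regular with $Q$ large. See also [DK, Question 1.1] and [EM, Questions 1.1 and 1.2].

**Previous results.**

- Carnot groups give examples with integer $Q$ [J].
- For $Q=d$, regularity and LLC imply (PI) [Se] and rectifiability [D].
- Non-integer $Q$ occurs in topological dimension one [BP, L].
- Analytic dimension $1$ occurs in every topological dimension, for spaces that are not manifolds [KS].
- The best result for manifolds is due to Eriksson-Bique and Le Donne [EL, Theorem 1.2]. They prove Theorem A below for $k=2$ and $d<Q\le\frac{d(d-1)+2}{2}$, which for $d=3$ means $Q\le4$. For larger $Q$ their examples are doubling but not Ahlfors regular.

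**Theorem A.** *Let $d\ge3$, $k\ge1$ and $Q>\max\{d,k+1\}$. There is a nonempty family $\mathcal F$ of pointed metric measure spaces that is compact in the pointed measured Gromov–Hausdorff topology and invariant under rescaling and change of basepoint, such that every member*

1. *is complete, geodesic and LLC, and is homeomorphic to $\mathbb R^d$ by a map taking its measure to Lebesgue measure;*
2. *is Ahlfors $Q$-regular and satisfies (PI);*
3. *has analytic dimension $k$, with a single global chart.*

*In particular, all weak tangents of members of $\mathcal F$ have these properties.*

**Theorem B.** *Suppose a complete, LLC, Ahlfors $Q$-regular space homeomorphic to $\mathbb R^d$ satisfies (PI) and has analytic dimension $k$. Then either $Q=k=d$, or $Q>d$ and $Q\ge k+1$.*

The case $k=2$ of Theorem A extends the main theorem of [EL] to every $Q>d$. The case $k=1$ answers both specific questions of Kleiner and Schioppa for all $d\ge3$. Every analytic dimension already occurs on $\mathbb R^3$. For $d\ge3$, the two theorems decide all triples $(d,k,Q)$ except those with $Q=k+1>d$. We do not treat that endpoint, or existence for $d=2$.

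**Method.** Our space is an inverse limit of triangulated manifolds. Each carries $k$ permutations of a net, which act as volume-preserving flows. To pass to the next scale, we build a graph with the required analytic properties. We then use cancelling handles to turn it into a retriangulation of the old manifold. Inverse limits as a source of Poincaré inequalities go back to [L, CK]. The topological step is in the spirit of [FO].

**Conventions.** On $\mathbb R^k$ we use the sup norm, and $\square(z,a)$ is the closed cube with centre $z$ and radius $a$. We choose, in order, a large number $D$, a small rational $\tau>0$, a large integer $m$, and a large integer $M$ such that $L=\tau M$ is an integer.

A constant is *universal* if it depends only on $d,k,Q$. Constants $C$ may also depend on $D$. Constants $C_*$ may also depend on $\tau$ and $m$, **but not on $M$**. Constants $K$ may depend on all these parameters.

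## 2. Two topological lemmas

A finite graph is *$R$-generated* from a subgraph if it can be built from that subgraph by these moves:

(a) add a new vertex with one edge to an existing vertex;

(b) add an edge between two vertices already joined by a path of length at most $R$.

For $R\ge5$, the moves allow two useful operations.

- To *zip* a path $u_0,\dots,u_l$, add the edges $u_tu_{l-t}$ from the middle outwards. This produces the edge $u_0u_l$ and raises each degree by at most one.
- A *ladder* is a sequence of edges $u_tu'_t$, its *rungs*, such that the pairs $u_t,u_{t+1}$ and $u'_t,u'_{t+1}$ are already at distance at most $2$. Once one rung is present, all the others can be added.

A *gallery* is a sequence of $d$-simplices in which consecutive ones share a facet.

**Lemma 1.** *Given $d\ge3$ and $R$, there is $R'$ with the following property. Let $B$ be a combinatorial $d$-ball, and let $G$ be a graph of degree at most $R$ that is $R$-generated from the $1$-skeleton of $B$. Suppose some $d$-simplices of $B$ are designated free, and each vertex $v$ of $B$ is within distance $R$ of a free simplex $t_v$. Suppose also that for each edge $uv$ of $B$, a gallery of at most $R$ free simplices joins $t_u$ to $t_v$.*

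*Then, changing only free simplices and leaving $\partial B$ fixed, one can obtain a combinatorial $d$-ball $B'$ of degree at most $R'$ that contains the vertices of $G$. The inclusion of these vertices is an $R'$-quasi-isometry from $G$ to $B'$.*

*Proof.* For each vertex $v$ of $G$ outside $B$, take a sphere $t_v=\partial\Delta^{d+1}$ with $v$ as a vertex. For each edge $uv$ outside $B$, remove small balls from the interiors of $t_u$ and $t_v$, and glue in a tube $S^{d-1}\times[0,1]$, respecting orientations. The resulting manifold $B_1$ has a triangulation of bounded degree and is quasi-isometric to $G$.

An edge $e$ added by move (b) closes a cycle of length at most $R+1$ whose other edges are older. Follow this cycle by a closed gallery of bounded length in $B_1$. Choose it to avoid non-free simplices of $B$, to run once through the tube of $e$, and to enter no younger tube. Each simplex is visited boundedly often.

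Since $d\ge3$, we can draw pairwise disjoint PL circles $\gamma_e$ in these galleries, missing the $(d-2)$-skeleton. We arrange that $\gamma_e$ crosses the middle sphere of the tube of $e$ once, transversally.

Only finitely many patterns of arcs are needed in a simplex. Fix a subdivision for each pattern, first on the crossed facets and then on the $d$-simplices. Take second derived neighbourhoods of the circles, subdividing only simplices that meet them. This gives disjoint copies of $S^1\times D^{d-1}$ of bounded size. Replace each by $D^2\times S^{d-2}$, using a fixed triangulation for each combinatorial type. Throughout, we make every new simplex contain a new vertex.

The result $B'$ has bounded degree. It is quasi-isometric to $B_1$, because each surgery replaces a connected subcomplex of bounded size by another.

These surgeries come from attaching handles to $B\times[0,1]$. Since $\gamma_e$ misses younger tubes, we may attach the handles in the order of the moves. A move (a) contributes a cancelling $0$-handle and $1$-handle. A move (b) contributes a $1$-handle and a $2$-handle whose attaching circle meets the belt sphere transversally in one point. These also cancel [RS, Chapter 6]. Hence $B'$ is a PL ball. ∎

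**Lemma 2.** *Let $\mathcal K'$ be a PL subdivision of a locally finite complex $\mathcal K$. Consider the simplicial map between their barycentric subdivisions that sends the barycentre of each simplex to the barycentre of its carrier. Its fibres are compact contractible polyhedra, so it is proper and cell-like.*

*Proof.* The fibre over an interior point of the simplex $\kappa_0<\dots<\kappa_l$ is
$$F_l=\bigcup |C_0|\times\dots\times|C_l|.$$
Here $C_i$ is a nonempty chain of simplices with carrier $\kappa_i$, and $\max C_{i-1}<\min C_i$.

The order complex of the interior faces of a PL ball is a deformation retract of its interior. Thus $F_0$ is contractible.

A fibre of $F_l\to F_{l-1}$ is the order complex of the interior faces of the link of $t=\max C_{l-1}$ in $\kappa_l$. This link is a ball, since $t\subset\partial\kappa_l$. A PL surjection of compact polyhedra with contractible fibres is a homotopy equivalence [Sm]. Induction finishes the proof. ∎

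## 3. Models and their refinement

Let $Y$ be a triangulated $d$-manifold with totally ordered vertices. Identify each $d$-simplex, preserving order, with $\{1\ge t_1\ge\dots\ge t_d\ge0\}$. Cutting along the hyperplanes $lt_i\in\mathbb Z$ and $l(t_i-t_j)\in\mathbb Z$ gives the *edgewise subdivision* $\mathrm{es}_lY$ [EG].

Its vertices are the points with barycentric coordinates in $l^{-1}\mathbb Z$. We order them by extending the coordinatewise order. Then $\mathrm{es}_{l'}\mathrm{es}_lY=\mathrm{es}_{ll'}Y$, and each point of a $d$-simplex lies in at most $(d+1)!$ of its pieces.

Let $\rho$ be the length metric on $Y$ in which simplices are regular with unit edges. A *model of mesh $r$* consists of the following data.

- **(M1)** A connected combinatorial $d$-manifold $Y$ without boundary, with ordered vertices. For every $l$, each point lies in at most $D$ of the $d$-simplices of $\mathrm{es}_lY$.
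- **(M2)** A map $\phi:Y\to\mathbb R^k$, affine on simplices. It sends the vertices into a translate of $r\mathbb Z^k$ and changes by at most $Dr$ along each edge.
- **(M3)** A $D$-dense set $V$ of vertices, with permutations $\sigma_1,\dots,\sigma_k$ such that $\rho(v,\sigma_iv)\le D$ and $\phi(\sigma_iv)=\phi(v)+re_i$.

The permutations need not commute. Models exist for large $D$: take the $\mathbb Z^k$-cover of a triangulated $\#^k(S^1\times S^{d-1})$, an orbit $V$, and an equivariant $\phi$.

For an affine function $P$ on $\mathbb R^k$, put $\|P\|_{x,r}=|P(x)|/r+|\nabla P|$. A *jet field* on a model is a family of affine functions $P_y$, $y\in Y$, depending affinely on $y$ in each simplex. As in Whitney's extension theorem, we measure its consistency by
$$E(P)=\sup_{\text{edges }yy'}\|P_y-P_{y'}\|_{\phi(y),r}.$$

**Proposition 3.** *There is a universal $D$ such that, for all sufficiently small $\tau$, then large $m$, then large $M$, the following holds. Every model of mesh $r$ gives rise to a model $(Y^+,\phi^+,V^+,\sigma^+)$ of mesh $r/M$ with these properties.*

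- **(R1)** *There is a proper, cell-like, $\frac12$-Lipschitz map $g:Y^+\to Y$ with $|\phi^+-\phi\circ g|\le Cr$.*
- **(R2)** *There is an $N$-to-one surjection $\pi:V^+\to V$ with $\rho(gw,\pi w)\le C$ and $N\le K$. We may choose either $N\le M^Q$ or $N\ge M^Q$.*
- **(R3)** *For every jet field $P$ on $Y$ there is a jet field $P^+$ on $Y^+$ with*
$$E(P^+)\le\tfrac12E(P),\qquad \|P^+_y-P_{gy}\|_{\phi(gy),r}\le C_*E(P).$$

We call any outcome of the following construction a *refinement*. Normalize so that $r=1$ and $\phi$ sends vertices into $\mathbb Z^k$.

### Step 1. Sites

The $d$-simplices of $\mathrm{es}_mY$ are called *cells*. Those of its barycentric subdivision are called *sites*, and the facets of sites are called *walls*. Let $o_s$ be the barycentre of a site $s$. Adjacency across walls makes the sites into a $(d+1)$-regular graph $\Gamma$, which is $C$-quasi-isometric to $(Y,m\rho)$.

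For $v\in V$ choose a site $s_v\ni v$. Write $\sigma^a=\sigma_1^{a_1}\cdots\sigma_k^{a_k}$ for $a\in\mathbb Z^k$. For $|a|\le1$, choose a geodesic $\gamma_{v,a}$ in $\Gamma$ from $s_v$ to $s_{\sigma^av}$.

Let $T_v$ be the ball of radius $\Lambda$ about $s_v$, equipped with a geodesic spanning tree rooted at $s_v$. Choose the integer $\Lambda\le Cm$ so that these balls cover $\Gamma$, and so that $\gamma_{v,a}\subset T_{\sigma^bv}$ whenever $|b|\le2$. Each site belongs to at most $C$ of the $T_v$. Fix an integer $A\le C$ such that $|\phi(o_s)-\phi(v)|\le A-1$ for all $s\in T_v$.

Choose numbers $A+1=a_0>\dots>a_{\Lambda+1}=A$. Let $\beta_t:\mathbb R^k\to[0,1]$ be smooth, equal to $1$ on $\square(0,a_{t+1})$, and supported in the interior of $\square(0,a_t)$. With $t=t(v,s)$ denoting the depth of $s$ in $T_v$, put $\beta_{v,s}=\beta_t(\cdot-\phi(v))$ and
$$U_s=\bigcup_{v:\,s\in T_v}\square(\phi(v),a_t),\qquad S_s=\bigcup_{v:\,s\in T_v}\square(\phi(v),a_{t+1}).$$
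Every cube in these unions contains $I_s=\square(\phi(o_s),1)$. Moreover,
$$\square(\phi(v),A+2)\subset S_s\qquad\text{for all }s\in\gamma_{v,a},\tag{1}$$
because each point of this cube is within $A$ of $\phi(\sigma^bv)$ for some $|b|\le2$. Using (1) for roots and passing to the parent otherwise, we obtain:
$$\text{each }x\in U_s\text{ lies in }S_s\text{ or in }S_{s'}\text{ for a neighbour }s'.\tag{2}$$

### Step 2. An exact conservation law

Let $\mathbb L=M^{-1}\mathbb Z^k$. For $x\in\mathbb L$, write $x^i=x+e_i/M$ and $\Delta_iF(x)=F(x^i)-F(x)$.

Fix a smooth partition of unity $\chi_z=\chi(\cdot-z)$, $z\in\mathbb Z^k$, with $\operatorname{supp}\chi\subset(-1,1)^k$. Fix an integer $H\le C_*$ with $H\ge(d+3)|T_v|$ for all $v$. We use the same $\Lambda,A,H,\beta_t,\chi$ for all models.

Round the numbers $HL\chi_z(x)$ up or down to integers $N_z(x)$ with sum $HL$. For $s\in T_v$, put
$$F_{v,s_v}=\sum_{|z-\phi(v)|\le A+1}N_z,\qquad F_{v,s}=\Big\lfloor(d+3)L\sum_{s'\succeq s}\beta_{v,s'}\Big\rfloor\quad(s\ne s_v).$$
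The last sum runs over $s$ and its descendants in $T_v$. The function $F_{v,s_v}$ equals $HL$ on $\square(\phi(v),A+1)$ and vanishes off $\square(\phi(v),A+2)$. Define
$$\mathfrak m_{v,s}=F_{v,s}-\sum_{s'\text{ child of }s}F_{v,s'},\qquad \mathfrak m_s=\sum_v\mathfrak m_{v,s},\qquad \ell_s=\sum_v\lfloor L\beta_{v,s}\rfloor .$$
Superadditivity of the floor function gives $\mathfrak m_{v,s}\ge(d+3)\lfloor L\beta_{v,s}\rfloor$. Together with (1), this yields
$$\begin{gathered}(d+3)\ell_s\le\mathfrak m_s\le C_*L,\qquad \ell_s\le CL,\qquad \ell_s\ge L\text{ on }S_s,\\ \ell_s\text{ is constant on }I_s,\qquad \mathfrak m_s\le CL\text{ off }S_s,\qquad \mathfrak m_s=0\text{ off }U_s.\end{gathered}\tag{3}$$

Fix $x$ and $i$. Let $z,z'$ range over the corners of a unit lattice cube containing $x$ and $x^i$. We have
$$\sum_z(\chi_z\partial_i\chi_{z'}-\chi_{z'}\partial_i\chi_z)=\partial_i\chi_{z'}.$$
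Rounding, and then correcting a bounded defect, therefore gives integers $n_{zz'}$ with
$$\Delta_iN_{z'}(x)=\sum_z(n_{zz'}-n_{z'z}),\qquad |n_{zz'}-\tau H\chi_z(x)\partial_i\chi_{z'}(x)|\le C.$$

For an ordered pair of adjacent sites, define the *flux* $J_{ss'}=J^i_{ss'}(x)$ as the sum of these terms:

- $\Delta_iF_{v,s'}(x)$, for each tree $T_v$ in which $s'$ is a child of $s$;
- $n_{zz'}$, for each triple $(v,z,z')$ with $|z-\phi(v)|\le A+1$ such that $\gamma_{v,z'-z}$ passes from $s$ to $s'$.

Since each $\sigma^{z'-z}$ is a bijection, the terms of the second kind deliver the net amount $\Delta_iF_{v,s_v}$ to each root. Hence
$$\Delta_i\mathfrak m_s=\sum_{s'}(J_{s's}-J_{ss'}).\tag{4}$$
Also $|J_{ss'}|\le C_*$. By (1) and the choice of the $\beta_t$, we have $J_{ss'}=0$ unless $x,x^i\in S_s\cap U_{s'}$.

Each flux has at most $C$ terms, and each term is within $C$ of a smooth function. Thus there are functions $b^i_{ss'}$ with
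$$|\Delta_i\ell_s+J^i_{ss'}-b^i_{ss'}|\le C,\qquad \|b^i_{ss'}\|_{C^1}\le C_*.\tag{5}$$

### Step 3. The new permutations

Give each site $s$ the following $d+3$ *legs*:

- a *transport leg* $s\to s'$ for each neighbour $s'$, with length function $\ell_s$;
- an *anchor*, with length function $\ell_s$;
- a *reservoir*, with length function $\mathfrak m_s-(d+2)\ell_s\ge\ell_s$.

Write $\ell_\lambda$ for the length function of a leg $\lambda$. Let $W=\{0,\dots,L-1\}^q$, where $q$ is either $\max\{0,d-k-1\}$ or $\lceil Q\rceil$. Set
$$V^+=\{(\lambda,x,h,\omega):\ x\in\mathbb L,\ 1\le h\le\ell_\lambda(x),\ \omega\in W\}.$$
Fixing $\lambda,x,\omega$ gives a *column*. Fixing only $\lambda,x$ gives a *fibre*.

We now build a graph $G\supset V^+$. Give every fibre its lattice edges. For each site $s$ add a *hub*, a copy of the lattice graph $(U_s\cap\mathbb L)\times W$. Attach each nonempty column of $s$ to this hub by an edge from its bottom vertex to $(x,\omega)$. For $x\in S_s\cap U_{s'}$, also attach the column of $s\to s'$, by its top vertex, to the hub of $s'$.

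To define $\sigma_i^+$ over $x$, put $a_\lambda=\Delta_i\ell_\lambda+J_\lambda$. Here $J_\lambda=J_{ss'}$ for the leg $s\to s'$, and $J_\lambda=0$ for the other legs. Send
$$(\lambda,x,h,\omega)\longmapsto(\lambda,x^i,h+a_\lambda,\omega)$$
whenever the target exists. Call these pairs *shift edges*.

At the bottom of a column, this leaves $\max\{-a_\lambda,0\}$ vertices without an image and $\max\{a_\lambda,0\}$ without a preimage. At the top, the corresponding numbers are $\max\{J_\lambda,0\}$ and $\max\{-J_\lambda,0\}$.

By (4), the two totals agree over the column ends attached to the hub of any site $s$. For each $\omega$, list both kinds of leftover vertex column by column and match them in order. Call these pairs *matching edges at $s$*. This defines a permutation $\sigma_i^+$. Add all shift and matching edges to $G$.

Next we define $\pi$. For fixed $x,\omega$, allot the $\mathfrak m_s(x)$ leg vertices of $s$ to the various $v$, giving $\mathfrak m_{v,s}(x)$ of them to $v$. In total, $v$ is allotted $F_{v,s_v}(x)$ vertices. Send these to $\sigma^{\lfloor x\rfloor-\phi(v)}v$. Each $u$ with $\phi(u)=\lfloor x\rfloor$ then receives exactly $(2A+3)^kHL$ vertices. Thus
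$$N=(2A+3)^kH\,M^kL^{q+1}.$$
For the smaller value of $q$ we have $k+q+1=\max\{d,k+1\}<Q$, so $N\le M^Q$. For the larger value, $N\ge M^Q$.

### Step 4. Attaching the old manifold

Add the $1$-skeleton of $Y'=\mathrm{es}_{mL}Y$ to $G$.

Fix a $d$-simplex in $[\frac25,\frac35]^d$ whose vertices have distinct second coordinates. Let $\Theta:Y\to\mathbb R^d$ be affine on sites and send the barycentre of every $l$-face of $\mathrm{es}_mY$ to the $l$-th vertex of this simplex.

Use coordinates $(h,Mx,\omega)\in\mathbb Z^{1+k+q}$ on anchors, noting that $1+k+q\ge d$. Define
$$\Phi=(0,M\phi,0)+L(\Theta,0):Y\to\mathbb R^{1+k+q}.$$
In the metric $mL\rho$, the first summand is $C/(m\tau)$-Lipschitz. Therefore, for large $m$, the map $\Phi$ is affine and universally bi-Lipschitz on each site. For a vertex $y$ of $Y'$, let $x(y)$ be the $x$-coordinate of $\lfloor\Phi(y)\rfloor$.

By (3), the anchor of $s$ contains the lattice box
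$$\mathbf B_s=\{1\le h\le L,\ x\in I_s\cap\mathbb L,\ \omega\in W\}$$
with all its lattice edges. Its convex hull contains $\Phi(s)$. Join each vertex $y\in s$ of $Y'$ to all points of $\mathbf B_s$ within distance $R_1$ of $\Phi(y)$, where $R_1$ is a large universal constant.

For a wall $\alpha$, let $O_\alpha$ be the $1/m$-neighbourhood of the two sites containing it. Choose a vertex $y_\alpha$ of $Y'$ in the middle half of $\alpha$, and put $x_\alpha=x(y_\alpha)$. We require, with $\varepsilon=\tau/C$,
$$|x_\alpha-x_{\alpha'}|>6\varepsilon\qquad\text{if }\alpha\ne\alpha'\text{ and }O_\alpha\cap O_{\alpha'}\ne\emptyset.\tag{6}$$
A greedy choice achieves this. Indeed, each wall has at most $C$ competitors, and the available first coordinates of $x_\alpha$ are $C/M$-dense in an interval of length comparable to $\tau$.

Call $\square(x_\alpha,\varepsilon)$ the *window* of $\alpha=s\cap s'$. It lies in $I_s\cap I_{s'}$. Add three more kinds of edge.

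- **(E1)** In each reservoir fibre, join vertices that differ by $\lfloor\sqrt M\rfloor$ in a single coordinate.
- **(E2)** For each leg $s\to s'$, each $x$ in the window of $s\cap s'$, and each $\omega$, form a list. It runs down the reservoir column of $s$, up the column of $s\to s'$, and up the reservoir column of $s'$. Join entries whose positions differ by $\lfloor\log M\rfloor$.
- **(E3)** In each of the two legs across $\alpha$, take the column with the same $(x,\omega)$ as $\lfloor\Phi(y_\alpha)\rfloor$. Join its bottom vertex to $y_\alpha$.

### Step 5. Generating the graph

For a site $s$ in a cell $c$, let $c^{(1)}$ be the $1$-skeleton of $Y'$ in $c$. Let $G_s$ consist of $c^{(1)}$, the hub of $s$, and all columns attached to that hub. Include all edges among these vertices except matching edges at other sites.

**Lemma 4.** *After adding edges by zipping, $G_s$ has degree at most $R$ and is $R$-generated from $c^{(1)}$, with $R$ universal. Each zipped path is of one of these types:*

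- **(Z1)** *It lies over a pair $\{x,x^i\}$, in the hub and the nearest $C_*$ vertices of attached columns.*
- **(Z2)** *It lies in one reservoir fibre.*
- **(Z3)** *It lies over one point in the window of a wall $\alpha$ of $s$. It uses only $y_\alpha$, the legs across $\alpha$, and the hub, anchor and reservoir of $s$.*

*Edges leaving a reservoir start at height at most $\log M$.*

*Proof.* We first generate $\mathbf B_s$. Let $\delta$ be the Euclidean distance to $\Phi(s)$, which is a convex function, and put $n_0=\sqrt{1+k+q}$. From a point with $\delta\ge n_0$, one lattice step towards the nearest point of $\Phi(s)$ lowers $\delta$ by at least $1/(2n_0)$. This step stays in $\mathbf B_s$.

Add the points in order of increasing $\delta$, together with their edges to earlier points. A point with $\delta\le3n_0$ is joined to $c^{(1)}$ if $R_1$ is large. Adjacent points of this kind are connected by short paths through $c^{(1)}$, because $\Phi|_s$ is bi-Lipschitz.

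Any later point $z$ has an earlier neighbour. Given two earlier neighbours, descend from each until $\delta\le\delta(z)-2n_0$. Join the two endpoints by a short lattice path within $n_0$ of the segment between them. By convexity, this uses only earlier points. Thus all lattice edges can be added. The remaining edges to $c^{(1)}$ then close short cycles.

Next add the hub, in order of $\ell^1$-distance from one vertex over $I_s$. The hub is a union of boxes containing that vertex. Hence any two earlier neighbours of a point have a common earlier neighbour. The other edges between the hub and $\mathbf B_s$ close squares.

Add the remaining column vertices by move (a). Then add the edges in the $W$-directions as ladders starting at the hub.

For each $(x,i,\omega)$, the shift and matching edges in $G_s$ form a universally bounded number of ladders. Each ladder has a rung with both ends within $C_*$ of the hub along their columns. Obtain that rung by zipping a path of type (Z1), and complete the ladder.

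The edges (E1) form one ladder on each coordinate line. The edges (E2) in $G_s$ form one ladder for each list. In both cases, obtain the first rung by zipping along the line or list.

For (E3), zip the path that goes from $y_\alpha$ to $\lfloor\Phi(y_\alpha)\rfloor$, down the anchor to the hub, and along the transport column.

Every vertex lies on a universally bounded number of zipped paths, which gives the degree bound. The last assertion follows from these descriptions, since $C_*\le\log M$. ∎

From now on $G=\bigcup_sG_s$ includes the zipping edges. Along each edge, $x$ changes by at most a universal multiple of $1/M$. By (2) and Step 4, every vertex of $G$ belongs to $V^+$ or is adjacent to it.

### Step 6. The new manifold

For a wall $\alpha=s\cap s'$, let $G_\alpha$ consist of $y_\alpha$ and the doubly attached columns of the two legs across $\alpha$. Include their lattice edges, shift edges and edges (E3).

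This graph is connected, since $S_s\cap U_{s'}$ and $S_{s'}\cap U_s$ are unions of boxes containing $I_s\cap I_{s'}$. It lies in both $G_s$ and $G_{s'}$. Apart from vertices of $Y'$, different graphs $G_s$ share only vertices of the $G_\alpha$.

Suppose $\alpha$ lies in a facet between two cells. Choose a walk $u_0=y_\alpha,\dots,u_l$ around a spanning tree of $G_\alpha$. Choose a $(d-1)$-simplex $t\ni y_\alpha$ of $Y'$ in that facet. The two $d$-simplices containing $t$ form a ball with boundary $S$.

Replace this ball by a *finger*: the cylinder $S\times[0,l]$, triangulated layer by layer, with its far end coned off. The corresponding capped cylinder over $\partial t$ replaces $t$. No vertex or edge of $Y'$ is lost. After doing this for all such walls, each cell $c$ has become a combinatorial ball $B_c$ of universally bounded degree.

Form a graph $\widehat G_c$ from the $1$-skeleton of $B_c$ as follows.

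1. Attach separate copies of the graphs $G_s$, $s\subset c$, along $c^{(1)}$.
2. For each wall $\alpha$ inside $c$, join corresponding vertices of the two copies of $G_\alpha$.
3. For each wall $\alpha\subset\partial c$, join the finger vertex $(y_\alpha,j)$ to $u_j$, for $1\le j\le l$.

Starting at $y_\alpha$, the edges in items 2 and 3 can be added by move (b). So Lemma 1 applies to $\widehat G_c$ with universal constants. As free simplices we take:

- those of the fingers;
- those of the inner simplex of $c$, where all barycentric coordinates are at least $1/L$;
- a short gallery from each finger to the inner simplex.

Glue the resulting balls $B'_c$ along their boundaries to obtain $Y^+$. It is a PL subdivision of $\mathrm{es}_mY$, and it is universally quasi-isometric to $\bigcup_c\widehat G_c$.

Map $\bigcup_c\widehat G_c$ to $G$ by identifying copies and sending the $j$-th layer of each finger, $j\ge1$, to $u_j$. Send the cone point to $u_l$. This map is Lipschitz, its fibres have bounded diameter, and every edge of $G$ lifts. All these bounds are universal. Hence
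$$Y^+\text{ is quasi-isometric to }G\text{ with universal constants.}\tag{7}$$

Regard $V^+$ as a set of vertices of $Y^+$ by choosing one copy of each. Put $\phi^+=x$ on $V^+$. At every other vertex, use the value at a nearest point of $V^+$. By (7), conditions (M2) and (M3) hold with a universal constant.

Extend the vertex order of $Y'$ arbitrarily. No free simplex meets the $(d-2)$-skeleton of $\mathrm{es}_mY$. Near that skeleton $Y^+$ therefore equals $Y'$, and it inherits (M1) with the same $D$. Every other point lies in at most two balls $B'_c$, so it satisfies (M1) with a universal constant.

Choose $D$ larger than all these universal constants. Then $Y^+$ is a model. We also choose $D$ so that points of $V^+$ at $G$-distance at most $2$ are within distance $D$ in $Y^+$.

Let $g$ be the map of Lemma 2. It is $C/m$-Lipschitz and maps $B'_c$ into $c$. Properties (R1) and (R2) follow.

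### Step 7. Proof of (R3)

By homogeneity assume $E(P)=1$. Let $\theta_\alpha$ be a smooth cutoff at scale $\varepsilon$, equal to $1$ on $\square(x_\alpha,2\varepsilon)$ and supported in $\square(x_\alpha,3\varepsilon)$. Let $\zeta_\alpha$ be a $Cm$-Lipschitz cutoff on $Y$, equal to $1$ on the two sites containing $\alpha$ and supported in $O_\alpha$. Put
$$f_y(x)=P_y(x)+\sum_\alpha\theta_\alpha(x)\zeta_\alpha(y)\big(P_{y_\alpha}(x)-P_y(x)\big).$$
By (6), at most one term of the sum is nonzero. Near the window of $\alpha=s\cap s'$, the function $f_y$ is independent of $y\in s\cup s'$.

In the region $|x-\phi(y)|\le C$, we have $|P_{y_\alpha}(x)-P_y(x)|\le C/m$ for $y\in O_\alpha$. Consequently, in this region:

- $f_y(x)$ is $C$-Lipschitz in $y$;
- $\nabla f_y(x)$ is $C_*$-Lipschitz in $y$;
- $\|f_y-P_y\|_{C^2}\le C_*$.

To each vertex $w$ of $G$ outside the transport legs we assign a point $\psi(w)\in Y$. On $Y'$, let $\psi$ be the identity. On the hub and reservoir of $s$, put $\psi=o_s$. On its anchor, put
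$$\psi(z)=o_s+\max\{0,1-20\delta(z)/L\}\,\big((\Phi|_s)^{-1}(z')-o_s\big),$$
where $z'$ is the point of $\Phi(s)$ nearest to $z$. On the anchor, $\psi=o_s$ unless $h>L/3$ and $x$ lies well inside $I_s$.

Let $P^+_w$ be the first-order Taylor polynomial of $f_{\psi(w)}$ at $x(w)$. Along lattice edges, edges of $Y'$, and edges from $Y'$ to anchors, $\psi$ moves by at most $C/(mL)$. The same holds for shift edges in anchors and reservoirs. For all these edges $ww'$,
$$\|P^+_w-P^+_{w'}\|_{x(w),1/M}\le\frac C{m\tau}+\frac{C_*}M.\tag{8}$$

Now fix a smooth function $\vartheta$ equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$. On the leg $s\to s'$, put
$$\eta(x,h)=f_{o_s}(x)+\vartheta(h/L)\big(f_{o_{s'}}(x)-f_{o_s}(x)\big).$$
At its vertex $w=(x,h,\omega)$, let $P^+_w$ have value $\eta(x,h)$ at $x$ and partial derivatives
$$\partial_i\eta+M\,b^i_{ss'}(x)\,\partial_h\eta .$$
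We have $|M\partial_h\eta|\le C/(m\tau)$. The second derivatives of $\eta$ in the variables $(x,h/M)$ are bounded by $C_*$. This gives (8) for lattice edges in the fibres of the leg.

For a shift edge, Taylor's formula gives
$$M\,|\eta(x^i,h+a_\lambda)-P^+_w(x^i)|\le|a_\lambda-b^i_{ss'}(x)|\,|M\partial_h\eta|+C_*/M.$$
The gradient changes by at most $C_*/M$. So (8) follows from (5).

The remaining edges are the attachments to hubs, the matching edges, the edges (E1)–(E3), and the zipping edges. By Lemma 4 and the window property, both ends of each such edge carry Taylor polynomials of a single function $f_{o_s}$, at points at most $1/M$ apart. Thus (8) holds for every edge of $G$.

Transfer the jets to $Y^+$ using nearest points of $V^+$. By (7),
$$E(P^+)\le C/(m\tau)+C_*/M\le\tfrac12.$$
The second estimate in (R3) follows directly from the formulas. This proves Proposition 3. ∎

## 4. The limit space

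A *tower* is a sequence of models $(Y_j,\phi_j,V_j,\sigma)$, $j\in\mathbb Z$, of mesh $r_j=M^{-j}$, each a refinement of its predecessor. We also require numbers $\mu_j$ with
$$\mu_j=N_j\mu_{j+1},\qquad K^{-1}\le\mu_j/r_j^Q\le K,$$
where $N_j$ is the degree of $\pi:V_{j+1}\to V_j$.

Every choice in Steps 1–6 concerns a bounded part of a model and has boundedly many outcomes. The conditions imposed on these choices also involve only bounded parts. Hence, after translating the maps $\phi_j$, any sequence of pointed towers has a subsequence converging to a tower. Convergence means that the combinatorial data agree on larger and larger finite parts.

The same diagonal argument shows that towers exist. Refine any model repeatedly, using the two options in (R2) to keep $\mu_j/r_j^Q$ bounded above and below. Then shift the indices, rescale, and pass to a limit.

Fix a tower and put $X=\varprojlim(Y_j,g)$. For points $p=(p_j)$ and $p'=(p'_j)$, write $\rho_j(p,p')=\rho(p_j,p'_j)$. Then $\rho_{j+1}\ge2\rho_j$.

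The projections $X\to Y_j$ are proper and surjective. For $y\in Y_j$, choose a point $\hat y\in X$ over $y$. By (R1), the limit $\phi(p)=\lim_j\phi_j(p_j)$ exists. Summing (R1) and (R2) gives
$$|\phi(p)-\phi_j(p_j)|\le Cr_j,\qquad \rho_j(\hat u,\hat v)\le C\quad\text{if }u\in V_n,\ v=\pi^{n-j}u.\tag{9}$$

**Lemma 5.** *Let $\eta_0:Y_j\to\mathbb R$ be affine on simplices and change by at most $r_j$ along edges. There are continuous maps $\eta:X\to\mathbb R$ and $\nabla\eta:X\to\mathbb R^k$ with $|\eta(p)-\eta_0(p_j)|\le C_*r_j$ and $|\nabla\eta|\le C_*$. Moreover, if $n\ge j$ and $\rho_n(p,p')\le1$, then*
$$|\eta(p')-\eta(p)-\nabla\eta(p)\cdot(\phi(p')-\phi(p))|\le C_*2^{j-n}r_n.\tag{10}$$
*In particular, $|\eta(p')-\eta(p)|\le C_*r_n$ for such points.*

*Proof.* Regard $\eta_0$ as a jet field $P^j$ of constant functions. Apply (R3) repeatedly to obtain $P^n$ with $E(P^n)\le2^{j-n}$. Then $P^n_{p_n}$ converges to an affine function $P_p$, and
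$$\|P_p-P^n_{p_n}\|_{\phi(p),r_n}\le C_*2^{j-n}.$$
Put $\eta(p)=P_p(\phi(p))$ and $\nabla\eta(p)=\nabla P_p$. The left side of (10) equals $|(P_{p'}-P_p)(\phi(p'))|$, and all the claims follow. ∎

Apply the lemma with $\eta_0=r_j\rho(\cdot,p_j)$ on vertices, and sum along a geodesic in $Y_n$. This gives
$$r_j\rho_j(p,p')\le C_*\big(r_j+r_n\rho_n(p,p')\big)\qquad(n\ge j).\tag{11}$$

**The metric.** Put $\mathsf q(p,p')=\inf\{r_n:\rho_n(p,p')\le1\}$. Let $\mathsf d(p,p')$ be the infimum of the sums of $\mathsf q$ along finite chains from $p$ to $p'$. We claim that
$$K^{-1}\mathsf q\le\mathsf d\le\mathsf q.\tag{12}$$

Suppose $\mathsf q(p,p')=r_i$. Then $\rho_j(p,p')\ge2^l$ for $j=i+1+l$. Apply Lemma 5 with $\eta_0=r_j\min\{\rho(\cdot,p_j),2^l\}$ on vertices. For a sufficiently large fixed $l$, we get $|\eta(p)-\eta(p')|\ge r_j$.

This function $\eta$ changes by at most $K\mathsf q$ between any two points. When $\mathsf q\le r_j$, this is part of the lemma. Otherwise it follows from $|\eta|\le Kr_j$. Summing along chains proves (12).

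Thus $\mathsf d$ is a proper metric inducing the inverse limit topology, and $\phi$ is Lipschitz.

**The topology.** We use three classical theorems.

- A proper cell-like map between $d$-manifolds without boundary can be approximated by homeomorphisms [A, Si, Qu]. For $d=3$ this statement uses the Poincaré conjecture, proved by Perelman.
- An inverse limit of copies of a compact metric space, with bonding maps approximable by homeomorphisms, is homeomorphic to that space [B1].
- An increasing union of open subsets homeomorphic to $\mathbb R^d$ is homeomorphic to $\mathbb R^d$ [B2].

Let $O\subset Y_j$ be the open star of a vertex. By the first theorem, its preimages in the $Y_n$ are homeomorphic to $\mathbb R^d$. Their one-point compactifications form an inverse sequence of spheres with cell-like bonding maps. By the first two theorems, the preimage of $O$ in $X$ is homeomorphic to $\mathbb R^d$.

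By (12), every ball $B(p,r)$ lies in such a preimage of diameter at most $Kr$. Hence $X$ is LLC. By the third theorem, it is homeomorphic to $\mathbb R^d$.

**The measure.** Consider the sequences $(v_j)$ with $v_j\in V_j$ and $\pi v_{j+1}=v_j$. Give mass $\mu_j$ to each set $\{v_j=v\}$, $v\in V_j$. Let $\mu$ be the image of this measure under $(v_j)\mapsto\lim_{j\to\infty}\hat v_j$.

By (9), the mass belonging to $v\in V_j$ lands in $B(\hat v,Kr_j)$. Since $V_j$ is $D$-dense and $Y_j$ has bounded degree, $\mu$ is Ahlfors $Q$-regular.

## 5. The Poincaré inequality

Fix $n$ and a function $f:V_n\to\mathbb R$. For $j\le n$ and $Z\subset V_j$, let $[Z]\subset V_n$ be the set of descendants of $Z$. Let $B_j(v,R)$ denote a closed $\rho$-ball in $V_j$. Put
$$\operatorname{osc}Z=\min_{a\in\mathbb R}\sum_{u\in[Z]}|f(u)-a|,\qquad \Omega(v)=\operatorname{osc}B_j(v,3D),$$
$$|\nabla f|(u)=\max_{u'\in B_n(u,3D)}|f(u')-f(u)|.$$

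**Lemma 6.** *For $j<n$ and $v\in V_j$,*
$$\Omega(v)\le\Big(C\tau+\frac{C_*}{\log M}\Big)M\,\mathcal O+KM^{n-j}\mathcal G,$$
*where*
$$\mathcal O=\sum_{w\in\pi^{-1}B_j(v,C)}\Omega(w),\qquad \mathcal G=\sum_{u\in[B_j(v,K)]}|\nabla f|(u).$$

*Proof.* Use the notation of Section 3, with $V=V_j$ and $V^+=V_{j+1}$. All sites considered below lie in a $\Gamma$-ball $\mathcal S$ of radius $Cm$ about $s_v$. We choose it to contain every site whose legs meet $\pi^{-1}B_j(v,3D)$, together with their neighbours.

For $w\in V^+$, let $f_w$ be the mean of $f$ on $[w]$, and put $\nu=|[w]|$. If $w,w'\in V^+$ are at $G$-distance at most $2$, then
$$\nu|f_w-f_{w'}|\le\Omega(w),\qquad \sum_{[w]}|f-f_w|\le2\Omega(w).\tag{13}$$

We also use an elementary estimate for a function $\varphi$ on a lattice box $I$. Averaging over one coordinate at a time gives
$$\min_a\sum_I|\varphi-a|\le2\sum_i\max_t\sum_{z,\,z+te_i\in I}|\varphi(z+te_i)-\varphi(z)|.\tag{14}$$

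*(i) One reservoir fibre.* Fix $s$. Let $Z(x)$ be its reservoir fibre over $x$, and let $\bar f(x)$ be the mean of $f$ on $[Z(x)]$. For $x\in S_s$, let $\widetilde Z(x)$ be the union of the fibres over points within $C/M$ of $x$. These fibres have heights between $L/2$ and $C_*L$.

Every coordinate shift in a fibre is a composition of at most $C_*\sqrt M$ shifts by $1$ or $\lfloor\sqrt M\rfloor$. Also, shift edges pair at least half the vertices of adjacent fibres. Therefore (E1), (13) and (14) give
$$\operatorname{osc}\widetilde Z(x)\le C_*\sqrt M\sum_{w\in\widetilde Z(x)}\Omega(w).\tag{15}$$

*(ii) One reservoir.* Let $T=\sigma_i^{M^{n-j-1}}$, a permutation of $V_n$. Write $\bar u\in V^+$ for the ancestor of $u\in V_n$. By (7), (9) and (11),
$$\operatorname{dist}_G(\bar u,\overline{Tu})\le C_*,\qquad |x(\overline{T^tu})-x(\bar u)-te_i/M|\le C/M\quad(t\ge0).\tag{16}$$

Call a vertex of the reservoir *exposed* if its $G$-distance from the complement of this reservoir is at most the constant $C_*$ in (16). The graph $G$ has degree at most $C$. By the last assertion of Lemma 4, each fibre contains at most $C_*|W|\log M$ exposed vertices.

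Let $0\le t\le M/\log^2M$, and suppose that $x$ and $x'=x+te_i/M$ lie in $S_s$. Consider the points $u\in[Z(x)]$ for which some $\overline{T^{t'}u}$, $0\le t'<t$, is exposed. Since $T$ is a bijection, (16) bounds their proportion by
$$C_*\,t\log M/L\le C_*/\log M\le\tfrac12.$$
For every other $u$, the ancestors stay in the reservoir, so $T^tu\in[\widetilde Z(x')]$. Summing over these $u$ gives
$$\nu|Z(x)|\,|\bar f(x)-\bar f(x')|\le C_*\big(\operatorname{osc}\widetilde Z(x)+\operatorname{osc}\widetilde Z(x')\big)+2\sum_{[Z(x)]}|f-f\circ T^t|.$$

Now sum over $x$. The last terms contribute at most $2M^{n-j}\mathcal G$, because $\sigma_i$ is a bijection.

In each cube making up $S_s$, every coordinate shift is a composition of at most $C\log^2M$ shifts of the above size. There are at most $C$ such cubes, and all contain $I_s$. Thus, for $Z_s=\bigcup_{x\in S_s}Z(x)$, estimates (14) and (15) give
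$$\operatorname{osc}Z_s\le C_*\sqrt M\log^2M\;\mathcal O+KM^{n-j}\mathcal G.\tag{17}$$

*(iii) Different reservoirs.* Let $s,s'$ be adjacent. In each list of (E2), take the lowest $\lfloor L/2\rfloor$ vertices of the reservoir of $s$. Translate them along the list into the reservoir of $s'$, by a multiple of $\lfloor\log M\rfloor$.

This takes at most $CM/\log M$ jumps along edges (E2), and each edge is used at most that many times. We obtain a bijection $w\mapsto w'$ between subsets of $Z_s$ and $Z_{s'}$, each of relative size at least $1/C_*$, with
$$\nu\sum|f_w-f_{w'}|\le CM\mathcal O/\log M.$$
The set $\mathcal S$ is connected and has at most $C_*$ elements. Together with (17), this yields
$$\operatorname{osc}\bigcup_{s\in\mathcal S}Z_s\le\frac{C_*M}{\log M}\,\mathcal O+KM^{n-j}\mathcal G.\tag{18}$$

*(iv) The remaining columns.* Fix a site $s$ whose legs meet $\pi^{-1}B_j(v,3D)$, and fix $x\in U_s$ and $\omega$. Put $s'=s$ if $x\in S_s$. Otherwise use (2) to choose a neighbour $s'$ with $x\in S_{s'}$. Over $(x,\omega)$, consider the union of:

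- the columns of $s$ not contained in $Z_s$;
- the column of $s'\to s$, if $s'\ne s$;
- the lowest $L$ vertices of the reservoir column of $s'$.

By (3), this set has at most $CL$ vertices. It is connected by steps of $G$-length at most $2$. For any $a$, the sum of $\nu|f_w-a|$ over the set is therefore at most $C$ times the sum over those $L$ reservoir vertices, plus $CL\sum\Omega(w)$.

These sets have bounded overlap. Summing and using (13), we get
$$\Omega(v)\le C\operatorname{osc}\bigcup_{s\in\mathcal S}Z_s+CL\,\mathcal O.$$
Since $L=\tau M$, the lemma follows from (18). ∎

Now sum Lemma 6 over a set of vertices $v$. Each $w$ occurs in at most $C$ of the sums $\mathcal O$. Choose $\tau$ small, then $m$ as in Proposition 3, and then $M$ large, so that the total coefficient is at most $M/2$.

Put $E_j=\{v\}$, and let $E_{l+1}$ be the set of children of the $C$-neighbourhood of $E_l$. Since $g$ contracts distances, all descendants that arise lie in $[B_j(v,K)]$. Enlarging $K$ in the definition of $\mathcal G$, we obtain
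$$M^{l-n}\sum_{E_l}\Omega\le\tfrac12M^{l+1-n}\sum_{E_{l+1}}\Omega+K\mathcal G\qquad(j\le l<n).$$
At level $n$ we have $\Omega\le C|\nabla f|$. Iteration gives, uniformly in $n$,
$$\Omega(v)\le Kr_j\sum_{u\in[B_j(v,K)]}\frac{|\nabla f|(u)}{r_n}.\tag{19}$$
By chaining overlapping balls, the same estimate holds for $\operatorname{osc}B_j(v,R)$ for any fixed $R$, with $K$ depending on $R$.

Let $f$ now be a Lipschitz function on $X$, and let $r_{j+1}<r\le r_j$. Choose $v\in V_j$ near $p_j$, and choose $R\le K$ so that all the mass in $B(p,r)$ comes from $B_j(v,R)$. Apply the estimate to $u\mapsto f(\hat u)$, multiply by $\mu_n$, and let $n\to\infty$.

The limit of the left side dominates $\min_a\int_{B(p,r)}|f-a|\,d\mu$. On the right, for $p'\in B(\hat u,Kr_n)$ we have
$$|\nabla f|(u)\le2\sup_{B(p',K'r_n)}|f-f(p')|.$$
The reverse Fatou lemma therefore bounds the upper limit by $Kr\int_{B(p,Kr)}\operatorname{Lip}f\,d\mu$. This proves (PI).

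## 6. End of the proof of Theorem A

**The map $\phi$ is a chart.** Let $f$ be Lipschitz. Apply Lemma 5, after scaling, to the function $y\mapsto f(\hat y)$ on the vertices of $Y_j$. We obtain functions $\eta_j\to f$ uniformly, with $\nabla\eta_j$ uniformly bounded.

By Mazur's lemma, there are convex combinations $\tilde\eta_j$ that still converge uniformly to $f$, such that $\nabla\tilde\eta_j$ converges in $L^1_{\rm loc}$ to some $F\in L^\infty(X;\mathbb R^k)$. By (10), for every $a\in\mathbb R^k$,
$$\operatorname{Lip}(\tilde\eta_j-a\cdot\phi)\le K|\nabla\tilde\eta_j-a|.$$
Hence (PI) holds for $f-a\cdot\phi$ with $K|F-a|$ on the right.

Let $p$ be a Lebesgue point of $F$, and take $a=F(p)$. The mean oscillation of $f-a\cdot\phi$ on $B(p,r)$ is then $o(r)$. Since this function is Lipschitz and $\mu$ is Ahlfors regular, its uniform oscillation is also $o(r)$. So $f$ is differentiable at $p$ with respect to $\phi$.

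For uniqueness of the differential, let $a\ne0$, choose $i$ with $|a_i|=|a|$, and take $v\in V_j$ near $p_j$. For a large fixed $l$, let $p'$ be a point over $\sigma_i^lv$. By (9),
$$|a\cdot(\phi(p')-\phi(p))|\ge(l-C)|a|r_j\ge|a|r_j,\qquad \mathsf d(p,p')\le Kr_j.$$
Thus $\operatorname{Lip}(a\cdot\phi)>0$ everywhere, and the analytic dimension is exactly $k$.

**The family.** A complete doubling space with (PI) is quasiconvex [HKST, Chapter 8]. Replace $\mathsf d$ by its length metric, which is geodesic and bi-Lipschitz equivalent to $\mathsf d$. Let $\mathcal F$ be the pointed measured Gromov–Hausdorff closure of
$$\big\{(X,\mathsf d/r,\mu/\mu(B(p,r)),p):\ p\in X,\ r>0\big\}.$$
This family is compact and invariant under rescaling and change of basepoint. Its members are complete, geodesic and Ahlfors $Q$-regular.

Let $X'\in\mathcal F$ be a limit of such rescalings. Shift the indices of the corresponding towers so that the remaining scale factors lie in $[1,M]$. Pass to a subsequence along which these towers converge to a tower $\mathcal T$. By diagonalization, we may also assume that for each vertex $y$ of $\mathcal T$, the corresponding points $\hat y$ converge to a point $y'\in X'$.

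For vertices $y\in Y_j$ and $z\in Y_l$ with $l\ge j$, estimate (12) determines $\mathsf d(\hat y,\hat z)+r_j$, up to a factor $K$, from a finite part of the tower. Send a point $p$ of the limit space of $\mathcal T$ to $\lim_j y_j'$, where $y_j$ is a vertex nearest to $p_j$. This map is bi-Lipschitz and has dense image, so it is onto $X'$.

Any two Ahlfors $Q$-regular measures on a metric space are comparable. Therefore $X'$ is LLC, is homeomorphic to $\mathbb R^d$, satisfies (PI), and has a global chart of dimension $k$.

Finally, an infinite nonatomic Radon measure of full support on $\mathbb R^d$, $d\ge2$, is carried to Lebesgue measure by a homeomorphism. This is the Oxtoby–Ulam theorem; see [BE]. Theorem A follows. ∎

## 7. Proof of Theorem B

Hausdorff dimension dominates topological dimension, so $Q\ge d$. If $Q=d$, the space is rectifiable [D, Theorem 1.13] and $k=d$, as noted in [EL]. It remains to prove that $Q<k+1$ forces $Q=k=d$. In this section, constants depend on the given space.

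Blow up at a generic point of a $k$-dimensional chart. The blow-up theorem of Cheeger, Kleiner and Schioppa [CKS, §1] gives a space $(Z,\nu)$, a norm on $\mathbb R^k$, and a $1$-Lipschitz map $\varphi:Z\to\mathbb R^k$ with the following property.

> For every unit vector $e$, the measure $\nu$ is an integral of the arclength measures of unit-speed geodesic lines $\gamma$ satisfying $(\varphi\circ\gamma)'=e$.

The measure $\nu$ is Ahlfors $Q$-regular.

A limit of uniformly Ahlfors regular, uniformly LLC oriented $d$-manifolds is an LLC homology $d$-manifold, with controlled constants [D, §2.2 and Proposition 2.19]. Applying this at all scales shows that $Z$ is contractible. By Poincaré duality [Br],
$$H^d_c(Z;\mathbb Z)=\mathbb Z,\qquad H^i_c(Z;\mathbb Z)=0\quad(i\ne d).\tag{20}$$

**Preimages have small components.** Let $E\subset B(z,R)$ be compact, with $\operatorname{diam}\varphi(E)\lesssim r\le R$. Sliding $E$ along the lines produces $\gtrsim(R/r)^k$ subsets of $B(z,2R)$ with disjoint $\varphi$-images. Each has measure at least $\nu(E)$. Hence
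$$\nu(E)\lesssim r^kR^{Q-k}.$$

Let $I$ be an open cube of side $r$, and let $U$ be a component of $\varphi^{-1}(I)$. It is open, since $Z$ is locally connected. Suppose $\operatorname{diam}U\ge R\ge r$. Then the $r$-neighbourhood of $U$ contains $\gtrsim R/r$ disjoint balls of radius $r$ within one ball of radius $2R$. Therefore
$$(R/r)\,r^Q\lesssim r^kR^{Q-k}.$$
Since $Q<k+1$, it follows that $\operatorname{diam}U\lesssim r$. In particular, the fibres of $\varphi$ are totally disconnected, and $\varphi:U\to I$ is proper.

**A cohomological obstruction.** Each line stays in a single component $U$ while its image lies in $I$. Hence $\varphi_*(\nu|_U)$ is translation invariant inside $I$. It therefore equals $\theta(U)\mathcal L^k|_I$ for a constant satisfying
$$0<\theta(U)\lesssim r^{Q-k}.\tag{21}$$

The fibres of $\varphi$ are locally compact and totally disconnected, so they have no higher compactly supported cohomology. The Leray spectral sequence [Br] gives
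$$H^k_c(Z;\mathbb Z)=H^k_c(\mathbb R^k;\varphi_!\mathbb Z),$$
where $\varphi_!$ is the direct image with proper supports.

A section $u$ of $\varphi_!\mathbb Z$ over $I$ is a finite integer combination of the functions $1_U$. Assign to it the constant density of $\varphi_*(u\nu)$. This is compatible with restriction, so it defines a sheaf map $\varphi_!\mathbb Z\to\mathbb R$. We obtain a homomorphism
$$H^k_c(Z;\mathbb Z)\longrightarrow H^k_c(\mathbb R^k;\mathbb R)=\mathbb R.$$
Its image contains every $\theta(U)$: multiply the generator of $H^k_c(I;\mathbb Z)$ by the section $1_U$ and extend by zero.

The image is nonzero, so (20) forces $k=d$. The image is then cyclic, so the positive numbers $\theta(U)$ are bounded away from zero. Letting $r\to0$ in (21) gives $Q\le k$. Hence $Q=k=d$. ∎
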